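\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\MA}{{\rm MA}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\KE}{{\rm KE}}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
\newcommand{\pf}[1]{\noindent{\em Proof of #1.}}

\begin{document}

\begin{center}
{\Large\bf UNIFORM ENTROPY BOUNDS AND CSCK METRICS\\[4pt] ON FIBRATIONS WITH SINGULAR FIBERS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
{\footnotesize Constant scalar curvature K\"ahler metrics are constructed in adiabatic classes on equidimensional fibrations with ample or anti-ample relative canonical bundle and K-stable general fiber. The special fibers may have arbitrary singularities. The Mabuchi functionals of these classes are shown to be uniformly coercive exactly when a twisted Mabuchi functional on the base is coercive. The metrics then collapse to a minimizer of that functional, and their volume forms become K\"ahler-Einstein along the fibers. This extends Fine's theorem to singular fibers and confirms, in the $L^1$ topology of tensors, a prediction of Jian, Shi, and Song. The main tool is an expansion of the energy whose error is small compared to the entropy.}
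\end{abstract}

\section{Introduction}

Let $f:X\to Y$ be a holomorphic fibration of compact K\"ahler manifolds with $r$-dimensional fibers, and let $\eta$ and $\chi$ be K\"ahler forms on $X$ and $Y$. As $t\to0$, the adiabatic classes $[f^*\chi+t\eta]$ approach the boundary of the K\"ahler cone. We ask when they contain constant scalar curvature K\"ahler (cscK) metrics, and what becomes of these metrics in the limit. By the work of Chen and Cheng \cite{CC}, the decisive quantity in a fixed class is the entropy
\begin{equation}
\Ent(\mu)=\int_X\log\Big(\frac{\mu}{\Om}\Big)\,d\mu
\end{equation}
of the normalized volume form $\mu$ with respect to a smooth probability volume form $\Om$.

Guo and Phong \cite{GP} made the first estimates of \cite{CC} uniform in a degenerating background metric $\om$. They derived bounds for the energy, the potential and the volume form from an entropy bound, provided that $\Ric(\Om)\ge-K\om$ and that the average scalar curvature stays bounded. Estimates of this kind have led to cscK metrics on singular varieties \cite{BJT,PT,L}. They are also suited to Calabi-Yau fibers. In that setting cscK metrics were constructed by Jian, Shi, and Song \cite{JSS} near the canonical class and by Hattori \cite{Ha} over curves, and Fong and Liu \cite{FL} have recently identified the Gromov-Hausdorff limit of the former. For fibers with non-zero first Chern class the picture is different. The scalar curvature is then of size $r/t$, and the constants in these estimates blow up.

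Such fibers have mostly been treated by perturbation methods, which require $f$ to be a submersion. Fine \cite{F} constructed cscK metrics in this way and found the twisted cscK equation which the limit must satisfy, and Dervan and Sektnan \cite{DS} extended the construction to extremal metrics. But most fibrations in algebraic geometry have singular fibers, and no approximate solution is available near them. When $K_X$ is ample and $Y$ is a curve, Jian, Shi, and Song \cite[Theorem 1.2]{JSS} obtained cscK metrics from a numerical criterion for the $J$-equation, with singular fibers allowed. They predicted that these metrics converge to a twisted cscK metric on the base.

Our goal is to treat existence and convergence for canonically polarized and for Fano fibers, over a base of any dimension, with no restriction on the singularities of the fibers. We use no model near the singular fibers. Instead, each K\"ahler potential on $X$ is compared with the solution of an auxiliary Monge-Amp\`ere equation on $Y$, whose right hand side is the push-forward of its volume form. The resulting errors are bounded by a small multiple of the entropy, so the Mabuchi functional can absorb them.

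\section{Statement of the main results}

Throughout, $X$ and $Y$ are connected projective manifolds of dimensions $n>m\ge1$, and $f:X\to Y$ is a surjective morphism whose fibers $X_y$ are all connected of dimension $r=n-m$. The fibers may be reducible or non-reduced. We fix an ample line bundle $L$ on $X$, a K\"ahler form $\eta\in c_1(L)$, a K\"ahler form $\chi$ on $Y$, and a smooth probability volume form $\Om$ on $X$. We omit $f^*$ from the notation and put
$$dd^c=\tfrac{i}{2\pi}\partial\bar\partial,\qquad \hat\om_t=\chi+t\eta,\qquad V_t=\int_X\hat\om_t^n,\qquad v=\int_{X_y}\eta^r .$$
Let $Y^\circ$ be the complement of a hypersurface $D$ containing the critical values of $f$. The conditional probability measures of a measure $\mu$ on the fibers are denoted by $\mu_y$. We write $\Ent(\cdot|\cdot)$ for relative entropy and $\Ent_Y=\Ent(\cdot|f_*\Om)$, so that
\begin{equation}\label{chain}
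\Ent(\mu)=\Ent_Y(f_*\mu)+\int_Y\Ent(\mu_y|\Om_y)\,f_*\mu .
\end{equation}

On a compact K\"ahler manifold of dimension $d$, with K\"ahler form $\om$ of volume $V$, put $\om_\f=\om+dd^c\f$ and $\MA(\f)=V^{-1}\om_\f^d$. For a closed $(1,1)$-form $\beta$ put
$$E(\f)=\int_0^1\!\!\int\f\,\MA(s\f)\,ds,\quad E^\beta(\f)=\frac dV\int_0^1\!\!\int\f\,\beta\wedge\om_{s\f}^{d-1}ds,\quad J^\beta=E^\beta-c(\beta)E,$$
where the constant $c(\beta)$ makes $J^\beta$ translation invariant. The identity $E^{dd^cg}(\f)=\int g\,(\MA(\f)-\MA(0))$ allows $\beta$ to be a current with continuous potentials. The subscripts $t$, $Y$, $y$ refer to $(X,\hat\om_t)$, $(Y,\chi)$, $(X_y,\eta)$ respectively. Finally, set
$$E_y^*(p)=\sup_\psi\Big(E_y(\psi)-\int_{X_y}\psi\,dp\Big)\ge0,\qquad \gamma=\frac{f_*\eta^{r+1}}{(r+1)v},$$
where $p$ is a probability measure on $X_y$ and $\psi$ runs over K\"ahler potentials on $X_y$. We shall see that the positive current $\gamma$ has continuous potentials.

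\begin{theorem}\label{T1}
Let $\mu$ be a probability measure on $X$ with $H:=1+\Ent(\mu)<\infty$. Let $t\in(0,1]$, $\alpha=2^{-m}$, and let $\f$, $w$ be the finite energy solutions of
\begin{equation}\label{aux}
\MA_t(\f)=\mu\ \text{ on }X,\qquad \MA_Y(w)=f_*\mu\ \text{ on }Y.
\end{equation}

{\rm (i)} For each smooth closed $(1,1)$-form $\beta$ on $Y$, $\ |J_t^\beta(\f)-J_Y^\beta(w)|\le Ct^\alpha H$.

{\rm (ii)} We have
$$J^\eta_t(\f)-J_Y^\gamma(w)\le\int_YE^*_y(\mu_y)\,f_*\mu+Ct^\alpha H .$$

{\rm (iii)} If $\rho\in C^\infty(X)$ and $\eta+dd^c\rho+K_0\chi>0$ for some $K_0\ge0$, then
$$J^\eta_t(\f)-J_Y^\gamma(w)\ge\int_X\big(E_y(\rho)-\rho\big)\,d\mu-\e_\rho(t)H$$
for small $t$, where $\e_\rho(t)\to0$ as $t\to0$.

The constants $C$ are independent of $t$ and $\mu$, and $\e_\rho$ is independent of $\mu$.
\end{theorem}

For the application to cscK metrics we make the following assumption.

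\smallskip
(A) {\em Either $K_X$ is $f$-ample, and we set $\kappa=1$; or $-K_X$ is $f$-ample, some smooth fiber is K\"ahler-Einstein with finite automorphism group, and we set $\kappa=-1$.}
\smallskip

We take $L=\kappa K_X+f^*A$, with $A$ any line bundle on $Y$ which makes $L$ ample. We choose a form $a\in c_1(A)$ and take $\Om$ with $\Ric(\Om)=-\kappa(\eta-a)$. Following Berman \cite{Be}, we view Mabuchi functionals as functions of the volume form. Those of $(X,\hat\om_t)$ and of a smooth fiber are
\begin{equation}\label{mab}
M_t(\mu)=\Ent(\mu)+\kappa J_t^{\eta-a}(\f),\qquad M_y(p)=\Ent(p|\Om_y)+\kappa E^*_y(p).
\end{equation}
After enlarging $D$, each fiber over $Y^\circ$ has a unique K\"ahler-Einstein metric (see \cite{Do,O} for $\kappa=-1$). These metrics are the restrictions of $\eta+dd^c\psi_\KE$, where $\psi_\KE$ is smooth on $f^{-1}(Y^\circ)$ and
$$\mu^\KE_y:=\MA_y(\psi_\KE)=e^{\kappa\psi_\KE}\Om_y .$$
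The measure $\mu_y^\KE$ is the unique minimizer of $M_y$ \cite{Be}, and the minimum is $h(y)=\kappa E_y(\psi_\KE)$. For $\xi=\MA_Y(w)$ with $\Ent_Y(\xi)<\infty$, we define
\begin{equation}\label{MY}
M_Y(\xi)=\Ent_Y(\xi)+\int_Yh\,d\xi+\kappa J_Y^{\gamma-a}(w).
\end{equation}
The integral converges by Lemma \ref{L4} below. Put $\nu=e^{-h}f_*\Om$. By the fiber integral formula \cite{FS}, the form $\om_{WP}=\Ric(\nu)+\kappa(\gamma-a)$ on $Y^\circ$ is the semipositive Weil-Petersson form. Thus $M_Y$ is the Mabuchi functional of Fine's equation
$$\tr_{\om_Y}\big(\Ric(\om_Y)-\om_{WP}\big)={\rm const},$$
and the singular fibers enter through the behavior of $\nu$ along $D$.

\begin{theorem}\label{T2}
Under assumption {\rm (A)}, the following are equivalent.

{\rm (a)} There are $\delta,C>0$ with $M_Y\ge\delta\,\Ent_Y-C$.

{\rm (b)} There are $\delta,C,t_0>0$ with $M_t\ge\delta\,\Ent-C$ for all $t\in(0,t_0]$.

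When they hold, $[\hat\om_t]$ contains a cscK metric $\om_t$ for each $t\le t_0$, and $\Ent(\om_t^n/V_t)$ is bounded independently of $t$.
\end{theorem}

For a measure $\xi$ on $Y^\circ$, let $\hat\xi$ be the measure on $X$ with push-forward $\xi$ and conditional measures $\mu_y^\KE$.

\begin{theorem}\label{T3}
Assume {\rm (A)} and {\rm (a)}. Every sequence $t\to0$ has a subsequence along which the following holds, for a current $\om_Y=\chi+dd^cw$ such that $\xi=\MA_Y(w)$ minimizes $M_Y$.

{\rm (i)} $\om_t\to f^*\om_Y$ as currents, and $\om_t^n/V_t\to\hat\xi$ in total variation.

{\rm (ii)} Let $U\subset Y^\circ$ be an open set on which $\om_Y$ is a smooth K\"ahler metric, and put $\sigma_t=\om_Y+t(\eta+dd^c\psi_\KE)$. Then for every compact $K\subset U$,
$$\int_{f^{-1}(K)}|\om_t-\sigma_t|_{\sigma_t}\,\Om\longrightarrow0 .$$
\end{theorem}

Part (ii) gives convergence in $L^1_{\rm loc}$ of the tensors $\om_t$ to $f^*\om_Y$, and of the rescaled fiber metrics $t^{-1}\om_t|_{X_y}$ to the K\"ahler-Einstein metrics. We do not prove smooth or Gromov-Hausdorff convergence.

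Condition (a) is often easy to check. Let $\lambda=f_*(K_{X/Y}^{r+1})/\big((r+1)K_{X_y}^r\big)$ be the normalized CM class, so that $K_Y+\lambda=\kappa[\gamma-a]$.

\begin{corollary}\label{C1}
Assume {\rm (A)}, and that $K_Y+\lambda=c[\chi]$ with $c\ge0$. If $\kappa=-1$, assume also that all fibers are K-semistable Fano varieties. Then {\rm (a)} holds. Theorem \ref{T3} holds with $U=Y^\circ$ and without passing to subsequences, and $\Ric(\om_Y)=-c\,\om_Y+\om_{WP}$ on $Y^\circ$.
\end{corollary}

If $K_X$ is ample we may take $L=K_X$. Since $\gamma\ge\e\chi$ has continuous potentials, $K_Y+\lambda$ is then a K\"ahler class. So Corollary \ref{C1} applies to {\em every} equidimensional fibration of a canonically polarized manifold over a smooth base. For $m=1$ it gives the convergence predicted in \cite{JSS}, in the topologies of Theorem \ref{T3}.

\begin{corollary}\label{C2}
Assume {\rm (A)}, and that $Y$ is a curve with $2\,{\rm genus}(Y)+\deg\lambda>0$. If $\kappa=1$, assume that $(X,X_y)$ is log canonical for all $y$. If $\kappa=-1$, assume that all fibers are K-semistable. Then {\rm (a)} holds, and Theorem \ref{T3} holds with $U=Y^\circ$.
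\end{corollary}

This covers all non-isotrivial families of stable curves over a curve with smooth total space. It also covers Mori fiber spaces such as a general hypersurface of bidegree $(d,3)$ in ${\bf P}^1\times{\bf P}^3$, for any $d\ge1$. Indeed nodal cubic surfaces are K-stable \cite{OSS}, and $\deg\lambda=8d/9$.

\section{Proof of Theorem \ref{T1}}

We shall use the following standard facts \cite{GZ,BBEGZ}. We write $[E]_{\f_0}^{\f_1}=E(\f_1)-E(\f_0)$ and $I(\f_0,\f_1)=\int(\f_1-\f_0)(\MA(\f_0)-\MA(\f_1))$.

\smallskip
(1) The quantity $\int(\f_1-\f_0)\MA(\f_0)-[E]_{\f_0}^{\f_1}$ lies between $I(\f_0,\f_1)/(d+1)\ge0$ and $I(\f_0,\f_1)$. For $\f_i\le0$ we have $V^{-1}\int(-\f_0)\,\om_{\f_1}\wedge\dots\wedge\om_{\f_d}\le C_d\max_i|E(\f_i)|$.

(2) $\int g\,d\mu\le\Ent(\mu)+\log\int e^g\Om$. By the $\alpha$-invariant estimate, it follows that $\int(-\f)d\mu\le CH$ for every $\hat\om_1$-psh function $\f$ with $\sup\f=0$.

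(3) A sequence of probability measures with bounded entropy has a subsequence converging weakly in $L^1$. Along it the normalized potentials converge in $L^1$ and in energy, so $E$ and $J^\beta$ converge \cite[Theorem 2.17]{BBEGZ}. If the entropies also converge to that of the limit, then the measures converge in total variation, by strict convexity.

(4) Let $\dot\f$ be the initial velocity of the weak geodesic between two smooth K\"ahler potentials $\f_0$ and $\f_1$. Along it $E$ is affine, and $E^\beta$ is convex if $\beta\ge0$ \cite{C}. Hence
$$\dot\f\le\f_1-\f_0,\qquad [E]_{\f_0}^{\f_1}=\int\dot\f\,\MA(\f_0),\qquad [E^\beta]_{\f_0}^{\f_1}\ge\int\dot\f\,(\tr_{\om_{\f_0}}\beta)\,\MA(\f_0).$$
Moreover $E$ is convex along subgeodesics.

\smallskip
Since $f$ is equidimensional, it is flat and open, and fiber integrals of smooth $(r,r)$-forms are continuous on $Y$. We need three lemmas, which contain all that we use about the singular fibers. For a function $\f$ on $X$, put $\f^*(y)=\max_{X_y}\f$.

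\begin{lemma}\label{L1}
{\rm (i)} The current $\gamma$ has continuous local potentials.

{\rm (ii)} If $w\le0$ is continuous and $\chi$-psh, then for $0\le j\le m$,
$$S_j:=\int_X(1-w)(\chi_w+\chi)^{m-j}\wedge\eta^{r+j}\le C(1+|E_Y(w)|).$$

{\rm (iii)} If $\f$ is continuous and $\hat\om_t$-psh, there is a smooth $(1+Ct)\chi$-psh function $\tilde u$ on $Y$ with $\f^*\le\tilde u\le\f^*+Ct$.
\end{lemma}

\pf{Lemma \ref{L1}} Let $kL$ be very ample. Each fiber is disjoint from the common zero set of some $r+1$ sections of $kL$. So there are finitely many balls $U_i$ covering $Y$, and finite surjective maps $(f,q_i):f^{-1}(U_i)\to U_i\times{\bf P}^r$, such that
$$\eta=\eta_i+dd^cg_i,\qquad \eta_i=k^{-1}q_i^*\om_{FS}\le C\eta,\qquad |g_i|\le C_0,$$
with $g_i$ smooth. As $\eta_i^{r+1}=0$, we have $\eta^{r+1}=dd^cg_i\wedge R_i$, where $R_i=\sum_l\eta^l\wedge\eta_i^{r-l}$ is closed and $0\le R_i\le C\eta^r$. Thus $f_*\eta^{r+1}=dd^cf_*(g_iR_i)$, which proves (i).

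For (ii) we may assume that $w$ is smooth. The case $j=0$ is in (1). For $j\ge1$, let $T=(\chi_w+\chi)^{m-j}\wedge\eta^{j-1}$ and let $\zeta_i$ be a partition of unity subordinate to the $U_i$. Then
$$S_j=\sum_i\int g_i\,dd^c\big(\zeta_i(1-w)\big)\wedge T\wedge R_i\le C\int\big((1-w)\chi+\chi_w+dw\wedge d^cw\big)\wedge T\wedge\eta^r .$$
Integrating the last term by parts gives $S_j\le CS_{j-1}$.

For (iii), put $u_i=(\f+tg_i)^*$ on $U_i$. The maximum of $\f+tg_i$ over the fibers of $(f,q_i)$ is continuous and $(\chi+tk^{-1}\om_{FS})$-psh on $U_i\times{\bf P}^r$. Its maximum over ${\bf P}^r$ is $u_i$, which is therefore $\chi$-psh. Also $|u_i-\f^*|\le C_0t$. Choose $\zeta_i'\in C_c^\infty(U_i)$ with $\zeta_i'\ge0$ and $\max_i\zeta_i'=1$. In $\max_i(u_i+3C_0t\zeta_i')$, the $i$-th term does not contribute near $\partial U_i$. This maximum is thus continuous and $(1+Ct)\chi$-psh, and lies between $\f^*+2C_0t$ and $\f^*+4C_0t$. Richberg's regularization gives $\tilde u$. Q.E.D.

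\medskip
The next lemma controls the constants in Moser-Trudinger inequalities as the fibers degenerate. For $y\in Y^\circ$, $\delta>0$ and $\tau\ge0$, let
$$Z_{\delta,\tau}(y)=\sup_\psi\ e^{\tau E_y(\psi)}\int_{X_y}e^{-\delta\psi}\Om_y ,$$
where $\psi$ runs over bounded $\eta$-psh functions on $X_y$ with $\sup\psi=0$. We call a function on $Y^\circ$ {\em moderate} if it is bounded above by some $Z\ge1$ with $Z^b\in L^1(f_*\Om)$ for some $b>0$.

\begin{lemma}\label{L2}
If $\delta'>\delta$ and $Z_{\delta',\tau}$ is finite on a Zariski dense set, then $Z_{\delta,\tau}$ is moderate.
\end{lemma}

\pf{Lemma \ref{L2}} We reduce to finite dimensions by Demailly's approximation \cite{D}; see \cite{Zh} for a related use of quantization. Let $P$ denote any function of the form $C\,{\rm dist}(y,D)^{-C}$. Such functions are moderate. By the \L ojasiewicz inequality, $X_y$ is a graph over a ball of radius $1/P$ about each of its points, and $P^{-1}\eta^r\le\Om_y\le P\eta^r$.

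Fix $\delta<\delta_1<\delta'$. Let $N=k+k_0$, where $k_0$ is chosen below and $k$ is so large that $N\delta_1\le(k-\delta_1)\delta'$, that $NL$ is very ample, and that ${\cal V}=f_*(NL)$ is a vector bundle with fibers $H^0(X_y,NL)$. Let $d$ be its rank, and fix a smooth norm $\|\cdot\|$ on it. Again by the \L ojasiewicz inequality, this norm and the $L^2(\Om_y)$ norm agree up to a factor $P$. For a unit vector $s=(s_1,\dots,s_d)\in{\cal V}_y^d$ which is a basis, put
$$B_s=\frac1N\log\sum_j|s_j|^2\le C,\qquad \Psi(s)=e^{\tau E_y(B_s)}\int_{X_y}e^{-\delta'B_s}\Om_y .$$

Let $\psi$ be $\eta$-psh with $-T\le\psi\le\sup\psi=0$, and let $x\in X_y$. There is a section $\sigma\in{\cal V}_y$ with $\sigma(x)\ne0$ and $\int|\sigma|^2e^{-k\psi}\Om_y\le P|\sigma(x)|^2e^{-k\psi(x)}$. To obtain it, apply the Ohsawa-Takegoshi theorem on the ball of radius $1/P$ and cut off. Then solve $\bar\partial$ with the weight $k\psi+r\log\sum|\sigma_i|^2$, where the $\sigma_i$ are an orthonormal basis of the sections on $X$ of a fixed very ample multiple of $L$ that vanish at $x$. Since $\Ric(\Om_y)=\Ric(\Om)|_{X_y}$, the required positivity holds for some $k_0$ independent of $k,x,y$.

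Take an orthonormal basis for $\int|\cdot|^2e^{-k\psi}\Om_y$. Its norm is between $P^{-1}$ and $P$. After rescaling it to a unit vector $s$, we get
$$B_s\ge\psi-\log P,\qquad \int e^{NB_s-k\psi}\Om_y\le P .$$
H\"older's inequality with exponent $k/\delta_1$ then gives $e^{\tau E_y(\psi)}\int e^{-\delta_1\psi}\Om_y\le P\,\Psi(s)$.

As $B_s\ge-T-\log P$, the function $\Psi$ changes by a bounded factor on a ball of radius $P^{-1}e^{-NT/2}$ about $s$ in ${\bf P}({\cal V}_y^d)$. Hence $\Psi(s)\le Pe^{Nd^2T/q}\,W(y)$, where $W(y)$ is the $L^q$ norm of $\Psi$ on this projective space. Fix an integer $q$ with $\delta_2:=\delta_1-Nd^2/q>\delta$. For an arbitrary $\psi$, apply these bounds to $\max(\psi,-T)$. This gives
$$e^{\tau E_y(\psi)}\,\Om_y\{\psi\le-T\}\le PWe^{-\delta_2T},$$
and integration in $T$ yields $Z_{\delta,\tau}\le1+PW$.

It remains to see that $W$ is moderate. Let $R_y$ be the Chow form of $(X_y,NL)$, a polynomial on ${\cal V}_y^{r+1}$ which depends algebraically on $y$ up to scale. By \cite{Z,Pa},
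$$E_y(B_s)=\frac1{(r+1)N^{r+1}v}\log\frac{\|s^*R_y\|^2}{\|R_y\|^2}+O(1).$$
Now $W^qf_*\Om$ is the push-forward of a measure on the fiber product over $Y^\circ$ of ${\bf P}({\cal V}^d)$ and $q$ copies of $X$. On a log resolution of a compactification, this measure is locally $\prod|z_i|^{2a_i}dV$, up to factors $P^{\pm1}$. If a divisor with $a_i\le-1$ dominated $Y$, then $W$ would be infinite on a Zariski open set. But $W(y)<\infty$ whenever $Z_{\delta',\tau}(y)<\infty$. So all such divisors lie over a hypersurface $\{\sigma_0=0\}\supset D$, and $\int|\sigma_0|^CW^qf_*\Om<\infty$ for large $C$. By H\"older's inequality $W$ is moderate. Q.E.D.

\medskip
Every smooth fiber has a positive $\alpha$-invariant, and $Y^\circ$ is not a countable union of proper subvarieties. Therefore Lemma \ref{L2} applies with $\tau=0$ and some $\delta>0$. By Jensen's inequality there are $b,C>0$ such that
\begin{equation}\label{skoda}
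\int_Xe^{b(\f^*-\f)/t}\,\Om\le C
\end{equation}
for all continuous $\hat\om_t$-psh functions $\f$. We also note that $f_*\Om/\chi^m\le P$, so this density lies in $L^{1+b}(\chi^m)$ for some $b>0$.

The last lemma deals with the critical points of $f$, where $\ker df$ has dimension greater than $r$. It uses concentration along subvarieties, in the spirit of \cite{DP}.

\begin{lemma}\label{L3}
For any K\"ahler form $\eta'$ on $X$ and $\e>0$, there are $\rho'\in C^\infty(X)$ and $K>0$ such that $|\rho'|\le\e$, the form $\eta''=\eta'+dd^c\rho'+K\chi$ is K\"ahler, and $\tr_{\eta''}\eta'\le r+\e$.
\end{lemma}

\pf{Lemma \ref{L3}} Choose a finite filtration $X=X_0\supset X_1\supset\cdots$ by closed subvarieties such that $X_k\setminus X_{k+1}$ is smooth and the restriction of $f$ to it has locally constant rank. At a point $x$ of this stratum, $\ker df\cap T_xX_k$ is tangent to a fiber of the restriction, so it has dimension at most $r$.

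For $k\ge1$, let $Q_k$ be the sum of the squared norms of sections of a multiple of $L$ which generate the ideal of $X_k$. Put $\rho_i=2^{-i}\sum_k\log(4^{-i}+Q_k)$. Then
$$|\rho_i|\le Ci2^{-i},\qquad \beta_i:=dd^c\rho_i+C2^{-i}\eta'\ge0 .$$
At $x\in X_k\setminus X_{k+1}$ we have $\beta_i\ge2^idd^cQ_k$, and the null space of $dd^cQ_k$ is $T_xX_k$. Fix $\e'>0$ with $r/(1-\e')<r+\e$, and let $i_0$ be large. The traces of $\eta'$ with respect to
$$(1-\e')\eta'+\sum_{i=i_0}^K\beta_i+K\chi$$
are continuous functions which decrease, as $K\to\infty$, to a limit at most $r/(1-\e')$. By compactness one of them is less than $r+\e$ on all of $X$. We take $\rho'=\sum_{i=i_0}^K\rho_i$. Q.E.D.

\medskip
\pf{Theorem \ref{T1}} There are five steps. Until the last one, $\mu$ is a smooth volume form. Then $\f$ is smooth by Yau's theorem, and $w$ is continuous by Ko\l odziej's theorem.

\step1 We first expand the energies of a continuous $\chi$-psh function $u$ on $Y$. For $0\le j\le m$, let
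$$\mu_j(u)=\binom n{r+j}\frac{t^{r+j}}{V_t}\,\chi_u^{m-j}\wedge\eta^{r+j}.$$
Its mass $\pi_j$ is $O(t^j)$, and $\pi_0=1-O(t)$. With traces taken with respect to $\chi_u+t\eta$,
\begin{equation}\label{muj}
\MA_t(u)=\sum\mu_j,\quad \tr(\chi_u)\MA_t(u)=\sum(m-j)\mu_j,\quad \tr(t\eta)\MA_t(u)=\sum(r+j)\mu_j .
\end{equation}
The first two terms push forward to
\begin{equation}\label{push}
f_*\mu_0(u)=\pi_0\MA_Y(u),\qquad f_*\mu_1(u)=t\pi_0\,\frac{m\,\gamma\wedge\chi_u^{m-1}}{\int_Y\chi^m}.
\end{equation}
Set $G_t=E_t^\eta-\frac rtE_t$. Its derivative at $u$ is $t^{-1}\sum j\mu_j(u)$, and
\begin{equation}\label{JG}
J_t^\eta=G_t-b_tE_t,\qquad b_t=t^{-1}\sum j\pi_j=c_Y(\gamma)+O(t).
\end{equation}
Integrating along the path $su$ and using Lemma \ref{L1}(ii) for the higher terms, we obtain
\begin{equation}\label{base}
|E_t(u)-E_Y(u)|+|E_t^\beta(u)-E_Y^\beta(u)|+|G_t(u)-E_Y^\gamma(u)|\le Ct\big(1+|\sup u|+|E_Y(u)|\big).
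\end{equation}

\step2 We show that $\f$ and $w$ are close in energy. Let $\tilde u$ be given by Lemma \ref{L1}(iii). Add the same constant to $\f$ and $\tilde u$ so that $\sup\tilde u=0$, and put $u=\tilde u/(1+Ct)$. Then $u$ is smooth and $\chi$-psh, and
$$0\le u-\f\le\f^*-\f+Ct(1-u).$$
By (1), (2) and (\ref{skoda}),
\begin{equation}\label{uphi}
0\le[E_t]_\f^u\le\int_X(u-\f)\,d\mu\le CtH,\qquad \int_X(u-\f)\,\Om\le Ct .
\end{equation}
Normalize $w$ by $\int_Y(u-w)\chi^m=0$, so that $\sup w=O(1)$. By (1) and (2), $E_t(\f)$, $E_t(u)$ and $E_Y(w)$ are $O(H)$. So is $E_Y(u)$, since $\pi_0|E_Y(u)|\le|E_t(u)|$.

Let $T$ be $V_t^{-1}$ times a product of $n-1$ factors, each equal to $\hat\om_t+dd^cu$ or $\hat\om_t+dd^c\f$. Then $\int(u-\f)(\hat\om_t+dd^cu)\wedge T\le(n+1)[E_t]_\f^u$. By the Cauchy-Schwarz inequality,
$$\Big|\int(u-\f)\,dd^cu\wedge T\Big|\le I_t(u,\f)^{1/2}\Big(\int du\wedge d^cu\wedge T\Big)^{1/2}\le Ct^{1/2}H .$$
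A smooth form $\beta$ on $Y$ satisfies $\pm\beta\le C\hat\om_t$. It follows that
\begin{equation}\label{beta}
[E_t^\beta]_\f^u=O(t^{1/2}H).
\end{equation}

By (1), $\f$ maximizes $E_t-\int\cdot\,d\mu$. With (\ref{uphi}) and (\ref{base}), this gives
$$E_Y(u)-\int u\,d\mu\ge E_Y(w)-\int w\,d\mu-CtH .$$
Since $f_*\mu=\MA_Y(w)$, it follows from (1) that $I_Y(u,w)\le CtH$. By \cite[Lemma 1.9]{BBEGZ},
$$\int_Yd(u-w)\wedge d^c(u-w)\wedge\chi_\psi^{m-1}\le C\,I_Y(u,w)^{2\alpha}\max\big(I_Y(u,\psi),I_Y(w,\psi)\big)^{1-2\alpha}.$$
The right side is $O(t^{2\alpha}H)$ when $\psi$ is the average of $u$, $w$, $0$ and finitely many fixed bounded $\chi$-psh functions. We deduce that
\begin{equation}\label{mixed}
\int_Y|u-w|\chi^m=O(t^\alpha H),\qquad \int_Y(u-w)\,T_1\wedge\dots\wedge T_m=O(t^\alpha H),
\end{equation}
where each $T_i$ is $\chi_u$, $\chi_w$, or a fixed difference of closed positive currents with continuous potentials. The first bound is the Poincar\'e inequality. The second reduces to the first, when the $T_i$ are replaced one at a time by fixed smooth representatives, using integration by parts and the Cauchy-Schwarz inequality.

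In particular $E_Y$, $E_Y^\beta$ and $E_Y^\gamma$ take the same values at $u$ and $w$, up to $O(t^\alpha H)$. Together with (\ref{base})--(\ref{beta}), this proves (i), as well as
\begin{equation}\label{EE}
E_t(\f)=E_Y(w)+O(t^\alpha H).
\end{equation}

\step3 We prove (ii). Put $\underline\f(y)=tE_y(\f/t)$. For the moment let $w$ be any smooth $\chi$-psh function, and let $\dot\f$ be the initial velocity of the geodesic from $w$ to $\f$ in $(X,\hat\om_t)$. The explicit formulas for the energies give
$$[E_t^{\chi_w+t\eta}]_w^\f=(n+1)[E_t]_w^\f-\int(\f-w)\,d\mu .$$
Hence, by (4) and (\ref{muj}),
$$t[G_t]_w^\f=\big[(m+1)E_t-E_t^{\chi_w}\big]_w^\f-\int(\f-w)\,d\mu\le\sum_{j=0}^m(1+j)\int\dot\f\,d\mu_j(w)-\int(\f-w)\,d\mu .$$
For $j\ge1$ we use $\dot\f\le\f-w\le u-w$. For $j=0$ we use that the geodesic restricts on $X_y$ to a subgeodesic, which starts from a constant. By the convexity of $E_y$, we get $v^{-1}\int_{X_y}\dot\f\,\eta^r\le\underline\f(y)-w(y)$. Thus
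$$t[G_t]_w^\f\le\pi_0\int_Y(\underline\f-w)\MA_Y(w)-\int_X(\f-w)\,d\mu+\sum_{j\ge1}(1+j)\int_X(u-w)\,d\mu_j(w).$$

This inequality is preserved under uniform limits of $w$, so it holds for the solution of (\ref{aux}). For that choice, the first two terms on the right add up to
$$\pi_0\int(\underline\f-\f)\,d\mu+(1-\pi_0)\int(w-\f)\,d\mu ,$$
and $\int(w-\f)d\mu=O(t^\alpha H)$ by (\ref{uphi}) and (\ref{mixed}). The term with $j=1$ is $O(t^{1+\alpha}H)$ by (\ref{push}) and (\ref{mixed}). The terms with $j\ge2$ are at most $Ct^2H$ by Lemma \ref{L1}(ii), since $u\le0$. We divide by $t$ and use (\ref{JG}), (\ref{base}) and (\ref{EE}):
\begin{equation}\label{upper}
J_t^\eta(\f)-J_Y^\gamma(w)\le\frac{\pi_0}t\int_X(\underline\f-\f)\,d\mu+Ct^\alpha H .
\end{equation}
This implies (ii), by the definition of $E_y^*$.

\step4 We prove (iii). Apply Lemma \ref{L3} to $\eta'=\eta+dd^c\rho+K_0\chi$ and $\e\in(0,1)$. In this step the constants $C$ do not depend on $\e$, while those implicit in $O(\cdot)$ may. For small $t$, put
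$$\sigma=\rho+\rho',\qquad s=(K_0+K)t,\qquad \f_*=(1-s)u+t\sigma,\qquad \mu_*=\MA_t(\f_*).$$
The K\"ahler form of $\f_*$ is $\om_*=(1-s)\chi_u+t\eta''$. Therefore the signed measure
$$\Lambda=(t\,\tr_{\om_*}\eta'-r)\,\mu_*$$
satisfies $\Lambda\le\e\mu_*$. Its leading term in $t$ is a multiple of $(\eta'-\eta'')\wedge(\eta'')^{r-1}\wedge\chi_u^m$, whose push-forward is zero. So $\Lambda(X)=O(t)$, and $\int u\,d\Lambda=O(tH)$ by Lemma \ref{L1}(ii). It follows that $\Lambda$ has total variation at most $2\e+O(t)$. As $u-\f_*=su-t\sigma$, we get
\begin{equation}\label{s41}
t^{-1}\int(u-\f_*)\,d\Lambda\ge-C\e-O(tH).
\end{equation}

Let $\dot\f$ now be the initial velocity of the geodesic from $\f_*$ to $\f$. The function $\Phi=u-\f_*-\dot\f$ is non-negative. By (4), (1) and (\ref{uphi}),
\begin{equation}\label{s42}
\int\Phi\,d\mu_*\le I_t(\f_*,u)+[E_t]_\f^u\le CtH+O(t^2H).
\end{equation}
Here we used $I_t(\f_*,u)=\int(su-t\sigma)(\mu_*-\MA_t(u))$ and $\int u\,(\mu_*-\MA_t(u))=O(tH)$. From (4), (\ref{s41}) and (\ref{s42}),
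$$\Big[E_t^{\eta'}-\frac rtE_t\Big]_{\f_*}^\f\ge\frac1t\int\dot\f\,d\Lambda\ge\frac1t\int(u-\f_*)\,d\Lambda-\frac\e t\int\Phi\,d\mu_*\ge-C\e H-O(tH).$$
By (\ref{base}) and (\ref{beta}), $[E_t^\chi]_{\f_*}^\f=O(t^{1/2}H)$. Returning from $\eta'$ to $\eta$, we find
\begin{equation}\label{s43}
[G_t]_{\f_*}^\f\ge\int\rho\,d\mu_*-\int\rho\,d\mu-C\e H-O(t^{1/2}H).
\end{equation}

Next we compute $G_t(\f_*)$. With $\eta_\tau=\eta+\tau dd^c\sigma$, expansion in $t$ gives
$$\frac d{d\tau}G_t\big((1-s)u+t\tau\sigma\big)=\int_Y\Big(\frac rv\int_{X_y}\sigma\,(\eta-\eta_\tau)\wedge\eta_\tau^{r-1}\Big)\MA_Y(u)+O(t).$$
The integral of the inner bracket over $\tau\in[0,1]$ is $E_y(\sigma)-\int\sigma\,\MA_y(\sigma)$. Hence
$$G_t(\f_*)=G_t(u)+\int_YE_y(\sigma)\,\MA_Y(u)-\int_X\sigma\,d\mu_*+O(tH).$$
Replacing $\sigma$ by $\rho$ on the right costs at most $2\e$. The current $dd^cE_y(\rho)$ is a multiple of $f_*\big((\eta+dd^c\rho)^{r+1}-\eta^{r+1}\big)$, so it is admissible in (\ref{mixed}). We may therefore replace $\MA_Y(u)$ by $\MA_Y(w)=f_*\mu$ at the cost $O(t^\alpha H)$. Adding (\ref{s43}) and using (\ref{JG}), (\ref{base}) and Step 2, we arrive at
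$$J_t^\eta(\f)-J_Y^\gamma(w)\ge\int_X(E_y(\rho)-\rho)\,d\mu-C\e H-O(t^\alpha H).$$
Since $\e$ is arbitrary, this is (iii).

\step5 For a general $\mu$, fix $t$ and choose smooth volume forms converging to $\mu$ in $L^1$ and in entropy. By (3), statements (i) and (iii) pass to the limit. So does (\ref{EE}), with $\sup\f$ and $\sup w$ bounded. Along a subsequence, the potentials converge in $L^1$ on almost every fiber. As $E_y$ is upper semicontinuous, Fatou's lemma shows that (\ref{upper}) also passes to the limit, and (ii) follows. Q.E.D.

\section{Proof of Theorem \ref{T2}}

From now on we assume (A).

\begin{lemma}\label{L4}
There are $c_0>0$ and a moderate function $Z\ge1$ such that
$$M_y(p)\ge c_0\Ent(p|\Om_y)-\log Z,\qquad |h|+\Ent(\mu_y^\KE|\Om_y)\le\log Z .$$
\end{lemma}

\pf{Lemma \ref{L4}} If $\kappa=1$, then $M_y\ge\Ent(\cdot|\Om_y)$, and $h\le M_y(\eta^r/v)=\Ent(v^{-1}\eta^r|\Om_y)\le\log P$.

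If $\kappa=-1$, each $M_y$ with $y\in Y^\circ$ is coercive \cite{T,PSSW}. That is, $\Ent(p|\Om_y)\ge\delta_yE_y^*(p)-C_y$ for some $\delta_y>1$. Taking $p$ proportional to $e^{-\delta_y\psi}\Om_y$ shows that $Z_{\delta_y,\delta_y}(y)<\infty$. Interpolating with the $\alpha$-invariant estimate by H\"older's inequality, we find rational numbers $\delta'>\delta>1$ with $Z_{\delta',\delta}(y)<\infty$. One such pair serves for a Zariski dense set of $y$. By Lemma \ref{L2}, $Z_{\delta,\delta}$ is moderate, and (2) gives
$$\delta E_y^*(p)\le\Ent(p|\Om_y)+\log Z_{\delta,\delta}.$$
This proves the first inequality with $c_0=1-1/\delta$. The second follows from it and from $h\le M_y(\Om_y)\le0$, after replacing $Z$ by a power. Q.E.D.

\medskip
By (2), $\int\log Z\,d\xi\le C(1+\Ent_Y(\xi))$. Thus $M_Y(\xi)$ and $\Ent(\hat\xi)$ are finite whenever $\Ent_Y(\xi)$ is. By (\ref{chain}), for any $\mu$ of finite entropy,
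\begin{equation}\label{split}
\Ent(\mu)+\kappa\int_YE_y^*(\mu_y)f_*\mu+\kappa J_Y^{\gamma-a}(w)=M_Y(f_*\mu)+{\cal D}(\mu),
\end{equation}
where ${\cal D}(\mu)=\int_Y(M_y(\mu_y)-h)\,f_*\mu\ge0$.

\begin{lemma}\label{L5}
{\rm (i)} If $\Ent_Y(\xi)<\infty$, then $\limsup_{t\to0}M_t(\hat\xi)\le M_Y(\xi)$.

{\rm (ii)} If $\kappa=-1$, then $M_t(\mu)\ge M_Y(f_*\mu)+{\cal D}(\mu)-Ct^\alpha H$.

{\rm (iii)} Let $\kappa=1$. Suppose that $\mu_t\to\mu$ weakly with bounded entropy, along a sequence $t\to0$, and put $\xi=f_*\mu$. Then
$$\liminf\big(M_t(\mu_t)-\Ent(\mu_t)\big)\ge M_Y(\xi)+\Ent(\mu|\hat\xi)-\Ent(\mu).$$
\end{lemma}

\pf{Lemma \ref{L5}} Part (ii), and part (i) for $\kappa=1$, follow from Theorem \ref{T1}(i),(ii) and (\ref{split}). For the rest we apply Theorem \ref{T1}(iii) with $\rho=\zeta\psi_\KE$, where $\zeta\in C_c^\infty(Y^\circ)$ and $0\le\zeta\le1$. By concavity, $E_y(\rho)\ge\zeta E_y(\psi_\KE)$. Hence
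$$\int_X(E_y(\rho)-\rho)\,d\hat\xi\ge\int_Y\zeta E_y^*(\mu_y^\KE)\,d\xi .$$
Letting $t\to0$ and then $\zeta\uparrow1$ proves (i) for $\kappa=-1$.

In (iii), Theorem \ref{T1} and (3) bound the left side below by $\int(E_y(\rho)-\rho)d\mu+J_Y^{\gamma-a}(w)$. On each fiber, since entropy is non-negative,
$$\Ent(\mu_y|\Om_y)+E_y(\rho)-\int\rho\,d\mu_y\ge\zeta\big(h+\Ent(\mu_y|\mu_y^\KE)\big)\ge0 .$$
We integrate against $\xi$, let $\zeta\uparrow1$, and use (\ref{chain}). Q.E.D.

\medskip
\pf{Theorem \ref{T2}} Since $\Ent(\hat\xi)\ge\Ent_Y(\xi)$, Lemma \ref{L5}(i) shows that (b) implies (a). Assume now (a).

Suppose first that $\kappa=-1$. By Lemma \ref{L4} and (\ref{chain}),
$${\cal D}(\mu)\ge c_0\Ent(\mu)-C(1+\Ent_Y(f_*\mu)).$$
We also have ${\cal D}\ge\e{\cal D}$ for $0<\e<1$. For small $\e$, (a) therefore gives $M_Y(f_*\mu)+{\cal D}(\mu)\ge\e c_0\Ent(\mu)-C$. Then (b) follows from Lemma \ref{L5}(ii).

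Suppose next that $\kappa=1$, and normalize $\sup\f=0$. By (1), $|J_Y^{\gamma-a}(w)|\le C(1+|E_Y(w)|)$. So Theorem \ref{T1} with $\rho=0$ and (\ref{EE}) give, for small $t$,
\begin{equation}\label{weak}
M_t(\mu)\ge\tfrac12\Ent(\mu)-C(1+|E_t(\f)|).
\end{equation}
We remove the last term by convexity, as in \cite{BJT}. Since $\MA_t(0)\le C\Om$, the value of $M_t$ at $\f=0$ lies in a fixed interval $[0,C_1]$. We claim that if $R$ is large and $t$ is small, then $M_t\ge C_1+1$ wherever $|E_t(\f)|=R$.

If this failed for some $R$ along a sequence $t\to0$, the corresponding measures would have bounded entropy by (\ref{weak}). Let $\xi=\MA_Y(w)$ be the push-forward of a weak limit, with $\sup w=0$. By Lemma \ref{L5}(iii) and the lower semicontinuity of entropy, $M_Y(\xi)\le C_1+1$. By (a), (1) and (2), $|E_Y(w)|$ is then bounded independently of $R$. But (\ref{EE}) and (3) give $|E_Y(w)|\ge R-C$. This proves the claim.

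Along the geodesic from $0$ to $\f$, the supremum stays equal to $0$, $E_t$ is affine, and $M_t$ is convex \cite{BB,BDL}. Hence $M_t(\mu)\ge|E_t(\f)|/R$ whenever $|E_t(\f)|\ge R$. Together with (\ref{weak}), this gives (b).

Finally, (b) and (2) show that $M_t$ is proper. By \cite{CC}, there is a cscK metric $\om_t\in[\hat\om_t]$, and it minimizes $M_t$ \cite{BB,BDL}. Its Mabuchi energy is at most $\Ent(\MA_t(0))\le C$, so its entropy is bounded by (b). Q.E.D.

\section{Proof of Theorem \ref{T3}}

Write $\om_t=\hat\om_t+dd^c\f_t$ and $\mu_t=\om_t^n/V_t$. By (3), along a subsequence $\mu_t\to\mu$ weakly in $L^1$, and the potentials of $\xi_t=f_*\mu_t$ converge to the potential $w$ of $\xi=f_*\mu$. By (\ref{uphi}) and (\ref{mixed}), $\f_t\to w$ in $L^1(X)$ after adding constants. So $\om_t\to f^*\om_Y$ as currents. Since $\mu_t$ minimizes $M_t$, Lemma \ref{L5}(i) gives
\begin{equation}\label{inf}
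\limsup M_t(\mu_t)\le\inf M_Y .
\end{equation}

\step1 Let $\kappa=1$. By (\ref{inf}) and Lemma \ref{L5}(iii),
$$\big(M_Y(\xi)-\inf M_Y\big)+\Ent(\mu|\hat\xi)+\big(\limsup\Ent(\mu_t)-\Ent(\mu)\big)\le0 .$$
All three terms are non-negative, so they vanish. By (3), this proves (i).

\step2 Let $\kappa=-1$. We first check that $\nu$ has finite mass. Otherwise its normalized restrictions $\nu_j$ to a compact exhaustion of $Y^\circ$ satisfy $\Ent_Y(\nu_j)+\int h\,d\nu_j\to-\infty$. By Lemma \ref{L4}, $\Ent_Y(\nu_j)\to\infty$. Given $R>0$, put $s_j=R/\Ent_Y(\nu_j)$. The measures $(1-s_j)f_*\Om+s_j\nu_j$ converge to $f_*\Om$, and their entropies lie between $R-\log2$ and $R$. By (3), their values under $M_Y$ are at most $M_Y(f_*\Om)+o(1)$. This contradicts (a) when $R$ is large.

The first two terms in (\ref{MY}) therefore add up to the entropy $\Ent(\cdot|\nu)$ relative to a finite measure, which is lower semicontinuous. By Lemma \ref{L5}(ii) and (\ref{inf}), $\xi$ minimizes $M_Y$, $\Ent(\xi_t|\nu)\to\Ent(\xi|\nu)$, and ${\cal D}(\mu_t)\to0$. In particular $\xi_t\to\xi$ in total variation.

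Along a further subsequence, $M_y(\mu_{t,y})\to h(y)$ for $\xi$-almost every $y$. For such $y$ the measures $\mu_{t,y}$ have bounded entropy, by Lemma \ref{L4}. By (3) and the uniqueness of the minimizer of $M_y$, they converge to $\mu_y^\KE$ weakly and in entropy, hence in total variation. Dominated convergence now gives (i).

\step3 We prove (ii). On compact subsets of $f^{-1}(U)$, the form $\sigma_t$ is K\"ahler for small $t$, it dominates a fixed multiple of $\chi$, and $\sigma_t^n/V_t\to\hat\xi$ uniformly. Let $A_t=\sigma_t^{-1}\om_t$. By (i), $\det A_t\to1$ in $L^1_{\rm loc}$. For $\zeta\in C_c^\infty(U)$,
$$\int_X\zeta\,(\tr A_t-n)\frac{\sigma_t^n}{V_t}=n\int_X(\f_t-w-t\psi_\KE)\,\frac{dd^c\zeta\wedge\sigma_t^{n-1}}{V_t}\longrightarrow0 .$$
So the non-negative function $\tr A_t-n(\det A_t)^{1/n}$ tends to $0$ in $L^1_{\rm loc}$. By the equality case of the arithmetic-geometric mean inequality, the eigenvalues of $A_t$ tend to $1$ in measure. They are dominated by $\tr A_t$, which converges in $L^1_{\rm loc}$. Hence they converge in $L^1_{\rm loc}$ as well. Q.E.D.

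\section{Proof of Corollaries \ref{C1} and \ref{C2}}

We first note that $h$ is bounded below. If $\kappa=1$, then $h\ge0$. If $\kappa=-1$ and all fibers are K-semistable, the family maps $Y$ to the compact moduli space of smoothable K-polystable Fano varieties. By Li, Wang, and Xu \cite{LWX}, the Deligne metric of the K\"ahler-Einstein metrics extends to a continuous metric on the CM line bundle over this space. Its local weight on $Y$ differs from $-\log(\nu/\chi^m)$ by a continuous function. Hence $\nu\le C\chi^m\le C'f_*\Om$.

In both corollaries $\kappa(\gamma-a)=c\chi+dd^cg$ for a real number $c$ and a continuous function $g$ which is smooth on $Y^\circ$. Thus
\begin{equation}\label{last}
M_Y(\xi)=\Ent(\xi|e^{-g}\nu)+cJ_Y^\chi(w)+{\rm const},\qquad \Ent(\xi|e^{-g}\nu)\ge\Ent_Y(\xi)-C .
\end{equation}
Here $J_Y^\chi(w)=\sup_u(E_Y(u)-\int u\,d\xi)$ is non-negative and convex in $\xi$. By \cite{Be}, any minimizer satisfies
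\begin{equation}\label{tKE}
\MA_Y(w)={\rm const}\cdot e^{cw-g}\nu .
\end{equation}

If $c\ge0$, then (a) follows from (\ref{last}), and the minimizer is unique by strict convexity. Its potential is bounded, since $\nu$ has density in $L^{1+b}$. The function $g-\log(\nu/\chi^m)$ is $C\chi$-psh on $Y^\circ$, because $\om_{WP}\ge0$. It is at most $\log P$, by the proof of Lemma \ref{L4}. After adding a large multiple of $\log|\sigma_D|$, where $\sigma_D$ defines $D$, it therefore extends to a quasi-psh function on $Y$. The density in (\ref{tKE}) is thus $e^{\psi^+-\psi^-}$, with $\psi^\pm$ quasi-psh and locally bounded on $Y^\circ$. The Laplacian estimate of \cite{DL} and elliptic regularity show that $\om_Y$ is a smooth K\"ahler metric on $Y^\circ$. Applying $dd^c\log$ to (\ref{tKE}) gives its Ricci form. This proves Corollary \ref{C1}.

For Corollary \ref{C2}, we may rescale so that $\int_Y\chi=1$, which does not change $M_Y$. Then $c=2\,{\rm genus}(Y)-2+\deg\lambda>-2$. The density of $\nu$ lies in $L^q$ for all finite $q$. For $\kappa=-1$ this was shown above. For $\kappa=1$ we have $\nu\le f_*\Om$, and a computation on a log resolution shows that $f_*\Om/\chi$ grows at most like a power of $|\log{\rm dist}(y,D)|$ when the pairs $(X,X_y)$ are log canonical. By Skoda's estimate and H\"older's inequality, $\int e^{-sw}\nu\le C_s$ for all $s<1$ and all $\chi$-psh $w$ with $\sup w=0$. By (2),
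$$\Ent(\xi|e^{-g}\nu)\ge s\,I_Y(0,w)-C_s=2sJ_Y^\chi(w)-C_s .$$
Choosing $s\in(0,1)$ with $2s>-c$ in (\ref{last}) gives (a). Equation (\ref{tKE}) is now semilinear, and its finite energy solutions are smooth on $Y^\circ$. Q.E.D.

\begin{thebibliography}{BBEGZ}
{\footnotesize
\bibitem[Be]{Be} R. Berman, {\em A thermodynamical formalism for Monge-Amp\`ere equations, Moser-Trudinger inequalities and K\"ahler-Einstein metrics}, Adv. Math. 248 (2013).
\bibitem[BB]{BB} R. Berman and B. Berndtsson, {\em Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017).
\bibitem[BBEGZ]{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, and A. Zeriahi, {\em K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem[BDL]{BDL} R. Berman, T. Darvas, and C.H. Lu, {\em Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}, Geom. Topol. 21 (2017).
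\bibitem[BJT]{BJT} S. Boucksom, M. Jonsson, and A. Trusiani, {\em Weighted extremal K\"ahler metrics on resolutions of singularities}, arXiv:2412.06096.
\bibitem[C]{C} X.X. Chen, {\em The space of K\"ahler metrics}, J. Differential Geom. 56 (2000); {\em On the lower bound of the Mabuchi energy and its application}, Int. Math. Res. Not. (2000).
\bibitem[CC]{CC} X.X. Chen and J. Cheng, {\em On the constant scalar curvature K\"ahler metrics I, II}, J. Amer. Math. Soc. 34 (2021).
\bibitem[D]{D} J.-P. Demailly, {\em Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).
\bibitem[DP]{DP} J.-P. Demailly and M. P\u aun, {\em Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).
\bibitem[DS]{DS} R. Dervan and L.M. Sektnan, {\em Extremal metrics on fibrations}, Proc. London Math. Soc. 120 (2020).
\bibitem[DL]{DL} E. Di Nezza and C.H. Lu, {\em Complex Monge-Amp\`ere equations on quasi-projective varieties}, J. Reine Angew. Math. 727 (2017).
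\bibitem[Do]{Do} S. Donaldson, {\em Algebraic families of constant scalar curvature K\"ahler metrics}, Surveys in Differential Geometry 19.
\bibitem[F]{F} J. Fine, {\em Constant scalar curvature K\"ahler metrics on fibred complex surfaces}, J. Differential Geom. 68 (2004); {\em Fibrations with constant scalar curvature K\"ahler metrics and the CM-line bundle}, Math. Res. Lett. 14 (2007).
\bibitem[FL]{FL} F.T.-H. Fong and J. Liu, {\em Gromov-Hausdorff convergence of constant scalar curvature K\"ahler metrics near the canonical class}, arXiv:2610.21934.
\bibitem[FS]{FS} A. Fujiki and G. Schumacher, {\em The moduli space of extremal compact K\"ahler manifolds and generalized Weil-Petersson metrics}, Publ. RIMS 26 (1990).
\bibitem[GZ]{GZ} V. Guedj and A. Zeriahi, {\em Degenerate complex Monge-Amp\`ere equations}, EMS Tracts in Mathematics 26 (2017).
\bibitem[GP]{GP} B. Guo and D.H. Phong, {\em Uniform entropy and energy bounds for fully non-linear equations}, arXiv preprint (2022).
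\bibitem[Ha]{Ha} M. Hattori, {\em On K-stability of Calabi-Yau fibrations}, arXiv preprint (2022).
\bibitem[JSS]{JSS} W. Jian, Y. Shi, and J. Song, {\em A remark on constant scalar curvature K\"ahler metrics on minimal models}, arXiv:1805.06863.
\bibitem[LWX]{LWX} C. Li, X. Wang, and C. Xu, {\em Quasi-projectivity of the moduli space of smooth K\"ahler-Einstein Fano manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem[L]{L} Y. Liu, {\em Existence of singular cscK metrics on klt varieties}, arXiv:2611.40313.
\bibitem[O]{O} Y. Odaka, {\em On the moduli of K\"ahler-Einstein Fano manifolds}, Proceedings of the Kinosaki Symposium (2013).
\bibitem[OSS]{OSS} Y. Odaka, C. Spotti, and S. Sun, {\em Compact moduli spaces of del Pezzo surfaces and K\"ahler-Einstein metrics}, J. Differential Geom. 102 (2016).
\bibitem[PT]{PT} C.-M. Pan and T.D. T\^o, {\em Weighted cscK metrics on K\"ahler varieties}, arXiv:2412.07968.
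\bibitem[Pa]{Pa} S. Paul, {\em Geometric analysis of Chow Mumford stability}, Adv. Math. 182 (2004).
\bibitem[PSSW]{PSSW} D.H. Phong, J. Song, J. Sturm, and B. Weinkove, {\em The Moser-Trudinger inequality on K\"ahler-Einstein manifolds}, Amer. J. Math. 130 (2008).
\bibitem[T]{T} G. Tian, {\em K\"ahler-Einstein metrics with positive scalar curvature}, Invent. Math. 130 (1997).
\bibitem[Zh]{Zh} K. Zhang, {\em A quantization proof of the uniform Yau-Tian-Donaldson conjecture}, J. Eur. Math. Soc. 26 (2024).
\bibitem[Z]{Z} S. Zhang, {\em Heights and reductions of semi-stable varieties}, Compositio Math. 104 (1996).
}
\end{thebibliography}

\end{document}
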